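\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcounter{thms}
\newcounter{other}
\numberwithin{other}{section}
\newtheorem{theorem}[thms]{Theorem}
\newtheorem{corollary}{Corollary}
\numberwithin{corollary}{thms}
\newtheorem{proposition}[other]{Proposition}
\newtheorem{lemma}[other]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[other]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Strong factorization by closed forms]{Strong factorization of Hardy spaces by closed forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 42B30; Secondary: 42B20, 35F20}
\keywords{Hardy spaces, compensated compactness, div-curl products, closed forms, commutators, sparse domination}

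\begin{document}

\begin{abstract}
We show that every function in $\HH^p(\R^n)$, $1\le p<\infty$, is a single wedge product of closed forms of any prescribed degrees greater than one with sum $n$, and that the factors can be chosen continuously. If one of the degrees equals one, no continuous choice exists. Moreover, the div-curl product of $L^2$ fields is not onto $\HH^1(\R^n)$ for $n\ge3$. The factors are built by a sparse recursion.
\end{abstract}
\maketitle

\section{Introduction and statement of main results}

This article is about the range of the multilinear expressions of compensated compactness. We consider the equation
\begin{equation}\label{Main}
\omega_1\wedge\cdots\wedge\omega_m=h\,dx,\qquad \omega_i\in Z^{p_i}_{k_i},
\end{equation}
where $Z^r_k$ is the space of closed $k$-forms on $\R^n$ with coefficients in $L^r$. Throughout, $m\geq2$ and
\begin{equation}\label{Expo}
k_i\ge1,\quad k_1+\cdots+k_m=n,\qquad 1<p_i<\infty,\quad \frac1p=\frac1{p_1}+\cdots+\frac1{p_m}\le1.
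\end{equation}
For degrees $(1,\ldots,1)$ the left side of \eqref{Main} is a Jacobian determinant. For degrees $(1,n-1)$ it is the div-curl product $E\cdot B$ of a curl-free field $E$ and a divergence-free field $B$. In all cases it belongs to $\HH^p$, which denotes $L^p(\R^n)$ if $p>1$ and the real Hardy space if $p=1$.

We decide, for every choice of degrees and exponents, whether \eqref{Main} has a solution depending continuously on $h\in\HH^p$. It does when all degrees are at least two (Theorem \ref{Factor}), and it does not otherwise (Theorem \ref{NoSection}). We also exhibit functions in $\HH^p$ that are not div-curl products at all (Theorem \ref{NoDivCurl}).

The problem comes from the theory of commutators. On the line, factorization of analytic functions writes each element of $\HH^1$ as $fHg+gHf$ with $f,g\in L^2$, where $H$ is the Hilbert transform. In $\R^n$, Coifman, Rochberg and Weiss \cite{CRW} deduced from their commutator theorem a \emph{weak} factorization, that is, an infinite series of such terms. Coifman, Lions, Meyer and Semmes \cite{CLMS} proved that Jacobians, div-curl products and other compensated compactness quantities lie in $\HH^1$, obtained series decompositions by means of them, and asked whether these quantities are onto $\HH^1$. For the Jacobian, Iwaniec \cite{Iw} conjectured that there is even a continuous right inverse on every $\HH^p$.

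Lindberg \cite{Li} showed that the question has to be posed in homogeneous Sobolev spaces. Hyt\"onen \cite{Hy} obtained series decompositions into Jacobians for $p>1$, and Guerra, Koch and Lindberg \cite{GKL} proved that surjectivity would imply solvability with bounds. The recent preprint \cite{J} shows that the Jacobian does not map $\dot W^{1,np}$ onto $\HH^p$ for any $n\geq2$ and $1\le p<\infty$, and so disproves Iwaniec's conjecture. That theorem does not decide the other wedge products, in which the factors range over much larger classes. Our first result says that for most of them both questions have a positive answer.

\begin{theorem}\label{Factor}
Assume \eqref{Expo} and $k_i\ge2$ for all $i$. There are continuous maps $\mathcal E_i:\HH^p\to Z^{p_i}_{k_i}$ such that for every $h\in\HH^p$,
\[
\mathcal E_1(h)\wedge\cdots\wedge\mathcal E_m(h)=h\,dx,\qquad \|\mathcal E_i(h)\|_{L^{p_i}}\le C\|h\|_{\HH^p}^{p/p_i}.
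\]
The constant $C$ depends only on the degrees and the exponents.
\end{theorem}

Continuity always refers to the norm topologies. Theorem \ref{Factor} gives a one-term version of the Coifman--Rochberg--Weiss factorization. Let $T_k=d\,d^*(-\Delta)^{-1}$ be the Hodge projection onto closed $k$-forms. It is a self-adjoint matrix of second order Riesz transforms.

\begin{corollary}
Let $2\le k\le n-2$ and $1<r<\infty$. Every $h\in\HH^1$ can be written as
\[
h=\langle T_kf,g\rangle-\langle f,T_kg\rangle,\qquad \|f\|_{L^r}\|g\|_{L^{r'}}\le C\|h\|_{\HH^1},
\]
with $k$-forms $f,g$ that depend continuously on $h$. In particular $\int bh=\int\langle[b,T_k]f,g\rangle$ for all $b\in L^\infty$.
\end{corollary}

To see this, take $m=2$, $f=\mathcal E_1(h)$ and $*g=\mathcal E_2(h)$, so that $T_kf=f$ and $T_kg=0$.

The proof of Theorem \ref{Factor} uses the general idea of iterating over stopping cubes, as in the pointwise sparse domination of multilinear commutators due to Kunwar and Ou \cite{KO}, which builds on the linear case in \cite{LOR}. There, a commutator is estimated one generation of stopping cubes at a time. It does not see constants added to its symbols, so what is left after one step can be recentered on the next cubes, where the step is repeated. Our recursion constructs functions instead of estimating them. Its cancellation comes from the fact that a product of closed forms has integral zero. The first $m-1$ factors are sums of copies of one model form placed on the stopping cubes of $h$. The last factor is corrected one generation at a time, each error being a sum of mean zero functions on the next cubes. Two further ingredients are needed: the model form itself (Lemma \ref{Model}), and stopping cubes that move continuously with $h$ (Proposition \ref{Layers}).

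We turn to products with a factor of degree one. Grouping the other factors together makes such a product a div-curl product. In the next two theorems $n\ge2$, $1<r,s<\infty$ and $1/p=1/r+1/s\le1$.

\begin{theorem}\label{NoSection}
The map $(E,B)\mapsto E\cdot B$, defined on curl-free $E\in L^r$ and divergence-free $B\in L^s$, has no continuous right inverse on any nonempty open subset of $\HH^p$.
\end{theorem}

\begin{corollary}
Under \eqref{Expo}, the wedge product $Z^{p_1}_{k_1}\times\cdots\times Z^{p_m}_{k_m}\to\HH^p$ has a continuous right inverse if and only if $\min_ik_i\geq2$.
\end{corollary}

For Jacobians with equal exponents, this recovers the failure of Iwaniec's conjecture, first shown in \cite{J}, by a short fixed point argument. In a range of exponents, the div-curl product is not even onto.

\begin{theorem}\label{NoDivCurl}
Suppose that $r<n$ or $s<n/(n-1)$. Then there is a compactly supported $h\in\HH^p$ such that $E\cdot B=h$ has no solution in the unit ball with $E\in L^r$ curl-free and $B\in L^s$ divergence-free. For $p=1$ this covers every $r\ne n$.
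\end{theorem}

The question of Coifman, Lions, Meyer and Semmes is therefore settled for all products of two square integrable closed forms.

\begin{corollary}
Let $1\le k\le n-1$. The wedge product maps $Z^2_k\times Z^2_{n-k}$ onto $\HH^1(\R^n)$ if and only if $2\le k\le n-2$.
\end{corollary}

The case $n=2$ is the planar case of \cite{J}. All other cases follow from Theorems \ref{Factor} and \ref{NoDivCurl}.

\begin{remark}
We do not decide whether the div-curl product is onto when $n\geq3$, $r\ge n$ and $s\geq n/(n-1)$. For $\HH^1$ this leaves the single pair $(r,s)=(n,n')$. By Theorem \ref{NoSection}, a right inverse in this range could not be continuous.
\end{remark}

Section \ref{SecSparse} contains the continuous stopping time decomposition. The three theorems are proved in Section \ref{SecInverse}, and the model form is constructed in Appendix \ref{SecApp}. We first fix notation and list the classical results that will be used.

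\subsection{Definitions and standard facts}\label{SubSecDef}
Functions and forms are real, and $n$-forms are identified with functions. A form is closed if $d\omega=0$ in the sense of distributions on $\R^n$. A cube $Q$ has sides parallel to the axes, center $c_Q$ and side length $\ell(Q)$, and $\langle f\rangle_Q$ is the average of $f$ over $Q$. We write $Z^q_k(Q)$ for the forms in $Z^q_k$ that vanish outside $Q$, and $L^q_0(Q)$ for the functions in $L^q$ that vanish outside $Q$ and have integral zero. The ball of radius $\rho$ about the origin is $D_\rho$.

Let $\alpha\in L^r_{\rm loc}$ and $\beta\in L^s_{\rm loc}$ be closed forms of positive degree, with $1/r+1/s\le1$. Mollification shows that $\alpha\wedge\beta$ is closed. If the degrees add up to $n$ and one of the forms has compact support, then mollification, the Poincar\'e lemma and Stokes' theorem give
\begin{equation}\label{Cancel}
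\int_{\R^n}\alpha\wedge\beta=0 .
\end{equation}

We fix $3^n$ dyadic grids such that every cube lies in a cube of comparable size from one of them, and let $\D$ be their disjoint union. We use the following theorems.
\begin{itemize}
\item \emph{Atomic decomposition} \cite[Chapter III]{St}. The space $\HH^1$ consists of the sums $\sum a_i$ with $a_i\in L^\infty_0(Q_i)$ and $\sum\|a_i\|_\infty|Q_i|<\infty$. The infimum of the latter sums is an equivalent norm. Compactly supported $L\log L$ functions with integral zero belong to $\HH^1$.
\item \emph{Bartle--Graves} \cite{BG}. A bounded linear surjection between Banach spaces has a continuous right inverse that sends $0$ to $0$.
\item \emph{Bogovski\u{\i}} \cite{Bo}. If $\Omega$ is bounded, open and convex and $1<q<\infty$, then $\dv:W^{1,q}_0(\Omega;\R^n)\to L^q_0(\Omega)$ has a bounded linear right inverse.
\end{itemize}

\section{Continuous sparse decomposition of Hardy space functions}\label{SecSparse}

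The first step towards Theorem \ref{Factor} is to split $h$ into generations of mean zero pieces. Ordinary stopping cubes jump when $h$ varies. We replace them by cubes that have fixed centers and can grow continuously out of a point.

\begin{proposition}\label{Layers}
Let $1\le p<\infty$ and $K\ge2$. There are $c,C>0$ and, for each $j\in\Z$, a countable family of points $(z_{j,\nu})_\nu$, with the following property. To each $h$ with $\|h\|_{\HH^p}\le c$ one can assign open cubes $P_{j,\nu}$ centered at $z_{j,\nu}$, possibly empty, and functions $h_j$, such that:
\begin{enumerate}
\item For fixed $j$ the cubes $P_{j,\nu}$ are disjoint, and their unions $U_j$ satisfy
\[
\sum_{j\in\Z}K^{jp}|U_j|\le C.
\]
\item $h=\sum_jh_j$ a.e., $|h_j|\le K^j\chi_{U_j}$, and $h_j$ has integral zero over each $P_{j,\nu}$.
\item The family $(K^{jp}|P_{j,\nu}|)_{j,\nu}$ depends continuously on $h$ as an element of $\ell^1$. So does each $h_j$ as an element of $L^q$, for $p\le q<\infty$.
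\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a sparse bound.} Let $X$ be the Banach space of families $a=(a_Q)_{Q\in\D}$ with $a_Q\in L^\infty_0(Q)$ and
\[
\|a\|_X:=\Big\|\sum_{Q\in\D}\|a_Q\|_\infty\chi_Q\Big\|_{L^p}<\infty .
\]
The map $a\mapsto\sum_Qa_Q$ is bounded from $X$ to $\HH^p$, and we claim that it is onto. For $p=1$ this is the atomic decomposition.

For $p>1$, fix one grid and let $\mathcal S_k$ be the family of its maximal cubes with $\langle|h|\rangle_Q>2^{(n+1)k}$. These families are disjoint, and together they form the usual sparse collection $\mathcal S$ of $h$. Let $g_k$ equal $\langle h\rangle_Q$ on each $Q\in\mathcal S_k$, and $h$ elsewhere. Then $|g_k|\le2^n2^{(n+1)k}$, and $g_k\to h$ a.e.\ as $k\to\infty$. The functions $a_Q=(g_{k+1}-g_k)\chi_Q$, $Q\in\mathcal S_k$, have integral zero and add up to $h$. They satisfy
\[
\sum_{Q\in\mathcal S}\|a_Q\|_\infty\chi_Q\lesssim\sum_{Q\in\mathcal S}\langle|h|\rangle_Q\chi_Q\lesssim Mh,
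\]
where $M$ is the Hardy--Littlewood maximal operator. This proves the claim.

By the Bartle--Graves theorem we can write $h=\sum_Qa_Q$ with $a\in X$ depending continuously on $h$, and with $\|a\|_X\le1$ when $\|h\|_{\HH^p}\le c$.

\emph{Step 2: finite blocks.} Put $\Lambda(t)=(1-|t|)_+$, so that $\sum_{k\in\Z}\Lambda(t-k)=1$, and set $\Lambda(-\infty)=0$. Enumerate $\D$. Let $\varepsilon_Q\in[0,1]$ be the $X$-norm of what remains of $a$ when the entries preceding $Q$ are deleted. It is continuous in $a$ and positive if $a_Q\ne0$. Along the enumeration it decreases to zero, uniformly on compact subsets of $X$ by Dini's theorem. Define
\[
a_Q^\mu=\Lambda(\mu+\log_4\varepsilon_Q)\,a_Q,\qquad\mu=0,1,2,\ldots
\]
Then $a=\sum_\mu a^\mu$, and $a^\mu_Q\ne0$ forces $4^{-\mu-1}<\varepsilon_Q<4^{1-\mu}$. Hence $a^\mu$ has finitely many nonzero entries, and $\|a^\mu\|_X\le4^{1-\mu}$. Let
\[
F^\mu=2^\mu\sum_{Q\in\D}\|a^\mu_Q\|_\infty\chi_Q,\qquad F^\mu_Q=2^\mu\sum_{R\supseteq Q}\|a_R^\mu\|_\infty,
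\]
where $R$ runs over the grid of $Q$. We have $\|F^\mu\|_{L^p}\le4\cdot2^{-\mu}$, and $F^\mu\ge F^\mu_Q$ on $Q$. The cubes of one grid that contain a given point form a chain, so
\begin{equation}\label{Chain}
\sum_{Q:\,F^\mu_Q\le t}|a_Q^\mu|\le3^n2^{-\mu}t,\qquad t>0 .
\end{equation}

\emph{Step 3: exceptional sets.} Let $N=4^{n+1}$, $L=K^N$ and $\eta(t)=\min(1,(2t-1)_+)$. For $k\in\Z$ define
\begin{align*}
r_k(\mu,Q)&=32\,\ell(Q)\,\eta\big(L^{1-k}F^\mu_Q\big)\,\eta\big(4^{\mu+1}\varepsilon_Q\big),\\
\rho_k(x)&=\sup_{\mu,Q}\big(r_k(\mu,Q)-|x-c_Q|_\infty\big)_+ .
\end{align*}
The set $O_k=\{\rho_k>0\}$ is the union over $\mu$ of the sets
\[
O_k^\mu=\bigcup_Q\{x:|x-c_Q|_\infty<r_k(\mu,Q)\}.
\]
If $r_k(\mu,Q)>0$, then $Q\subset\{F^\mu>L^{k-1}/2\}$, and the corresponding cube in $O_k^\mu$ lies in $64Q$. The weak type $(1,1)$ bound for $M$ gives $|O_k^\mu|\lesssim|\{F^\mu>L^{k-1}/2\}|$. Consequently
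\begin{equation}\label{Pack}
\sum_{k\in\Z}L^{kp}|O^\mu_k|\lesssim2^{-\mu p},
\end{equation}
uniformly in $h$. In particular $r_k(\mu,Q)^n\lesssim L^{-kp}2^{-\mu p}$. So $\rho_k$ is bounded uniformly in $h$, and it is $1$-Lipschitz for the norm $|\cdot|_\infty$.

\emph{Step 4: the cubes.} Fix a continuous $\vartheta:\R\to[0,1]$ that equals $1$ on $[7,33]$ and vanishes outside $(6,34)$. For $\nu=(l,z)$ with $l\in\Z$ and $z\in2^l\Z^n$, let
\[
P^k_\nu=\big\{x:|x-z|_\infty<2^{l+1}\vartheta(2^{-l}\rho_k(z))\big\}.
\]
On this cube we have
\begin{equation}\label{Whit}
4\cdot2^l<\rho_k<36\cdot2^l .
\end{equation}
Give $\nu$ one of the colors $0,\ldots,N-1$ according to the residues of $l$ and $2^{-l}z$ modulo $4$. If $P^k_{(l,z)}$ meets $P^k_{(l',z')}$, then $|l-l'|\le3$ by \eqref{Whit}. If the colors also agree, then $l=l'$, and hence $z=z'$.

For $j=Nk+\gamma$ with $0\le\gamma<N$, let the $P_{j,\nu}$ be the cubes $P^k_\nu$ of color $\gamma$. They are disjoint and lie in $O_k$, so (1) follows from \eqref{Pack}.

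\emph{Step 5: the functions.} For $\nu=(l,z)$ put
\[
w_{k,\nu}(Q)=\Lambda\big(\log_2\rho_k(c_Q)-l-4\big)\prod_{i=1}^n\Lambda\big(2^{-l}(c_Q-z)_i\big),
\]
and for $j=Nk+\gamma$ put
\[
h_j=\sum_{\mu,Q}\ \sum_{\nu\text{ of color }\gamma}\Lambda\big(\log_LF_Q^\mu-k\big)\,w_{k,\nu}(Q)\,a_Q^\mu .
\]
Suppose that $\Lambda(\log_LF^\mu_Q-k)\,a_Q^\mu\ne0$. Then $r_k(\mu,Q)=32\ell(Q)$, so $\rho_k(c_Q)\ge32\ell(Q)$ and $\sum_\nu w_{k,\nu}(Q)=1$. It follows that $\sum_jh_j=h$, with absolute convergence a.e.

If in addition $w_{k,\nu}(Q)>0$, then $8<2^{-l}\rho_k(c_Q)<32$ and $|c_Q-z|_\infty<2^l$. Therefore $\ell(Q)<2^l$ and $\vartheta(2^{-l}\rho_k(z))=1$, which gives $Q\subset P^k_\nu$. Thus $h_j$ vanishes outside $U_j$ and has integral zero over each $P_{j,\nu}$. By \eqref{Chain}, $|h_j|\le AK^j$ with $A=2\cdot3^nL$. To obtain (2), replace $c$ by $c/A$, apply the construction to $Ah$, and divide the resulting functions by $A$.

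\emph{Step 6: continuity.} Let $h^{(i)}\to h$, and mark the objects attached to $h^{(i)}$ with the same superscript. Fix $\mu$. By Step 2 there is a finite set of cubes $Q$, independent of $i$ and $k$, outside which $a_Q^\mu$ and $r_k(\mu,Q)$ vanish along the whole sequence. Each of these quantities is continuous in $h$. Also, along the sequence the sets $O_k^\mu$ stay in one bounded set and are empty for large $k$. Large $\mu$ are controlled uniformly by \eqref{Pack}. We conclude that:
\begin{enumerate}
\item[(a)] $\rho_k^{(i)}\to\rho_k$ uniformly, and $|O_k^{(i)}\triangle O_k|\to0$;
\item[(b)] for fixed $k$ and $\epsilon>0$, the sets $\{\rho_k^{(i)}>\epsilon\}$ lie in one bounded set;
\item[(c)] $\sup_i\sum_{|k|>k_0}L^{kp}|O_k^{(i)}|\to0$ as $k_0\to\infty$.
\end{enumerate}

By (a), the measure of each cube $P^k_\nu$ converges. Fix $k$ and $\epsilon$. By (b) and the uniform bound for $\rho_k$, only finitely many $\nu=(l,z)$ with $2^l\ge\epsilon$ ever give a nonempty cube. The cubes with $2^l<\epsilon$ lie in $\{0<\rho^{(i)}_k<36\epsilon\}$. By (a), the upper limit of the measures of these sets is at most $|\{0<\rho_k\le37\epsilon\}|$, which tends to zero with $\epsilon$. Together with (c), this proves the convergence in $\ell^1$.

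Finally, for fixed $\mu$ the part of $h_j$ coming from $a^\mu$ is a finite sum over $Q$ of terms that are continuous in $L^p$, and its norm is at most $4^{1-\mu}$. So $h_j^{(i)}\to h_j$ in $L^p$. These functions are uniformly bounded, so they also converge in $L^q$.
\end{proof}

\section{Right inverses of wedge products}\label{SecInverse}

\subsection{Factors of degree at least two}
This subsection proves Theorem \ref{Factor}. Reordering the factors changes only a sign, so we may assume that $k:=k_m$ is the largest degree. The following lemma, proved in Appendix \ref{SecApp}, lets us divide by a closed form on the single cube $Q_0=(0,1)^n$.

\begin{lemma}\label{Model}
There are forms $\sigma_i\in Z^\infty_{k_i}(Q_0)$, $1\le i\le m-1$, whose product $\sigma=\sigma_1\wedge\cdots\wedge\sigma_{m-1}$ has the following property. For every $1<q<\infty$ there is a bounded linear map $R:L^q_0(Q_0)\to Z^q_k(Q_0)$ with $\sigma\wedge Rf=f$.
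\end{lemma}

\begin{proof}[Proof of Theorem \ref{Factor}]
Put
\[
\theta_i=p/p_i,\qquad\theta=\theta_m,\qquad q=2p_m,
\]
so that $\sum_i\theta_i=1$ and $q\theta/2=p$. Extend $R$ to $L^q(\R^n)$ by applying it to $(f-\langle f\rangle_{Q_0})\chi_{Q_0}$. For a cube $P$, let $\sigma_{i,P}$, $\sigma_P$ and $R_P$ be obtained by translating and dilating the arguments of all coefficients from $Q_0$ to $P$. This preserves closedness, $L^\infty$ norms and operator norms. For empty $P$ these objects are zero.

Let $K$ be large, with $K^{\theta_i}\ge2$ for all $i$. Given $\|h\|_{\HH^p}\le c$, apply Proposition \ref{Layers} and write $e_j=K^{jp}|U_j|$. Until $K$ is fixed below, implicit constants depend on neither $K$ nor $h$.

For $i<m$ and $j\in\Z$ define the bounded closed forms
\[
s_i^j=\sum_\nu\sigma_{i,P_{j,\nu}},\qquad\omega_i^j=\sum_{l\le j}K^{l\theta_i}s_i^l,\qquad\alpha^j=\omega_1^j\wedge\cdots\wedge\omega_{m-1}^j .
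\]
The cubes of one generation are disjoint, so $\|s_i^j\|_\infty\lesssim1$ and
\begin{equation}\label{Top}
\alpha^j=K^{j(1-\theta)}\Big(\sum_\nu\sigma_{P_{j,\nu}}+\tau^j\Big),\qquad\|\tau^j\|_\infty\lesssim K^{-\min_i\theta_i},
\end{equation}
where $\tau^j$ is closed.

\emph{Division within one generation.} Let $Y_j\subset L^q$ be the closed subspace of functions that vanish outside $U_j$ and have integral zero over each $P_{j,\nu}$. The operator $R_j^0=\sum_\nu R_{P_{j,\nu}}$ maps $L^q$ to $Z^q_k$ with norm $\lesssim1$. By \eqref{Cancel}, the operator $V_jf=\tau^j\wedge R_j^0f$ maps $L^q$ into $Y_j$. For large $K$ its norm is at most $1/2$. Set
\[
R_j=K^{-j(1-\theta)}R_j^0\sum_{t=0}^\infty(-V_j)^t .
\]
Then $R_jf$ is closed and vanishes outside $U_j$, and \eqref{Top} gives
\begin{equation}\label{Divide}
\|R_j\|_{L^q\to L^q}\lesssim K^{-j(1-\theta)},\qquad\alpha^j\wedge R_jf=f\quad\text{for }f\in Y_j .
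\end{equation}

\emph{Passing to the next generation.} We claim that
\begin{equation}\label{Local}
(\alpha^j-\alpha^{j-1})\wedge\beta\in Y_j\qquad\text{for all }\beta\in Z^q_k .
\end{equation}
Expand $\alpha^j$ using $\omega_i^j=\omega_i^{j-1}+K^{j\theta_i}s_i^j$. Each term of $\alpha^j-\alpha^{j-1}$ has a factor $s_i^j$, so it vanishes outside $U_j$. Multiplying the term by $\chi_{P_{j,\nu}}$ amounts to replacing this factor by $\sigma_{i,P_{j,\nu}}$. The result is a bounded closed form with compact support, so \eqref{Local} follows from \eqref{Cancel}.

Define $S_j:Z^q_k\to Z^q_k$ by
\[
S_j\beta=\beta-R_j\big((\alpha^j-\alpha^{j-1})\wedge\beta\big).
\]
By \eqref{Top}--\eqref{Local},
\begin{equation}\label{Step}
\alpha^j\wedge S_j\beta=\alpha^{j-1}\wedge\beta,\qquad\|S_j\|\le C_0,
\end{equation}
with $C_0$ independent of $K$. We now fix $K$ so large that also $C_0K^{-\theta/2}\le1/2$.

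\emph{The last factor.} We have $h_l\in Y_l$ and
\[
\|R_lh_l\|_{L^q}\lesssim K^{l\theta}|U_l|^{1/q}=K^{l\theta/2}e_l^{1/q}.
\]
Hence the series
\begin{equation}\label{Beta}
\beta^j=R_jh_j+\sum_{l<j}S_jS_{j-1}\cdots S_{l+1}R_lh_l
\end{equation}
converges in $Z^q_k$, uniformly in $h$, and
\[
\|\beta^j\|_{L^q}\lesssim K^{j\theta/2}\sum_{l\le j}2^{l-j}e_l^{1/q}.
\]
By \eqref{Divide} and \eqref{Step},
\begin{equation}\label{Partial}
\alpha^j\wedge\beta^j=\sum_{l\le j}h_l .
\end{equation}
Since $\beta^j=R_jh_j+S_j\beta^{j-1}$, the difference $\Delta^j=\beta^j-\beta^{j-1}$ lies in the range of $R_j$ and so vanishes outside $U_j$. The bound for $\beta^j$ shows that $\beta^j=\sum_{l\le j}\Delta^l$. By Young's inequality on $\Z$, it also gives
\begin{equation}\label{Young}
\sum_j\|K^{-j\theta/2}\Delta^j\|_{L^q}^q\lesssim\sum_je_j\lesssim1 .
\end{equation}

\emph{Summation.} For $J\subset\Z$ let $\mathcal A_J=\sup_{j\in J}K^j\chi_{U_j}$ and $e(J)=\sum_{j\in J}e_j$. Then $\|\mathcal A_J\|_{L^p}^p\le e(J)$. Summing a geometric series gives $\sum_{j\in J}K^{j\epsilon}\chi_{U_j}\le C_\epsilon\mathcal A_J^\epsilon$ for every $\epsilon>0$. Therefore
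\begin{equation}\label{TailOne}
\Big\|\sum_{j\in J}K^{j\theta_i}|s_i^j|\Big\|_{L^{p_i}}\lesssim e(J)^{1/p_i},\qquad i<m .
\end{equation}
By H\"older's inequality in $j$,
\[
\sum_{j\in J}|\Delta^j|\lesssim\Big(\sum_j|K^{-j\theta/2}\Delta^j|^q\Big)^{1/q}\mathcal A_J^{\theta/2}.
\]
Both factors lie in $L^q=L^{2p_m}$, so \eqref{Young} yields
\begin{equation}\label{TailTwo}
\Big\|\sum_{j\in J}|\Delta^j|\Big\|_{L^{p_m}}\lesssim e(J)^{1/q}.
\end{equation}
Thus, as $j\to\infty$, the forms $\omega_i^j$ converge in $L^{p_i}$ to closed forms $\omega_i(h)$, $i<m$, and $\beta^j$ converges in $L^{p_m}$ to a closed form $\omega_m(h)$. All of these have norm $\lesssim1$. Passing to the limit in \eqref{Partial} gives $\omega_1(h)\wedge\cdots\wedge\omega_m(h)=h$.

\emph{Continuity.} Let $h$ run through a convergent sequence, and fix $j$. Dilations act strongly continuously on $L^1$ and $L^q$. Hence each $\sigma_{i,P_{j,\nu}}$ converges in $L^1$, and each $R_{P_{j,\nu}}$ converges strongly. This remains true when the limit cube is empty, because $\|R_Pf\|_{L^q}\lesssim\|f\chi_P\|_{L^q}$. By Proposition \ref{Layers}(3), the cubes outside a suitable finite set of indices have uniformly small total measure. So $s_i^j$ converges in $L^1$, and $R_j^0$ converges strongly.

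It follows that $\alpha^j$ and $\tau^j$ converge in measure. They are uniformly bounded, so multiplication by them converges strongly on $L^q$. Hence $V_j$, $R_j$ and $S_j$ converge strongly. By \eqref{Beta} and Proposition \ref{Layers}(3), $\beta^j$ converges in $L^q$. The forms $\Delta^j$ vanish outside sets of bounded measure, so they also converge in $L^{p_m}$. Finally, $e(\{|j|>j_0\})\to0$ as $j_0\to\infty$, uniformly along the sequence. By \eqref{TailOne} and \eqref{TailTwo}, each $\omega_i(h)$ is therefore continuous in $L^{p_i}$.

The maps defined by $\mathcal E_i(0)=0$ and
\[
\mathcal E_i(h)=\big(\|h\|_{\HH^p}/c\big)^{\theta_i}\,\omega_i\big(c\,h/\|h\|_{\HH^p}\big),\qquad h\neq0,
\]
have all the required properties.
\end{proof}

\subsection{A factor of degree one}
A curl-free field has a scalar potential, $E=\nabla\phi$, and the chain rule then constrains the product $h=E\cdot B$. Let $\zeta$ be a test function and let $G$ be Lipschitz and piecewise $C^1$. Since $r\ge s'$, we may test $\dv B=0$ against $\zeta G(\phi)$. This gives
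\begin{equation}\label{ChainRule}
\int\zeta\,G'(\phi)\,h=-\int G(\phi)\,B\cdot\nabla\zeta .
\end{equation}
So $h$ cannot correlate with a rapidly oscillating function of $\phi$. A continuous right inverse would allow us to produce such a correlation by a fixed point argument.

\begin{proof}[Proof of Theorem \ref{NoSection}]
Suppose that a continuous right inverse exists on a nonempty open set. This set contains a compactly supported function $h_0$. The inverse is bounded on a neighborhood of $h_0$, say $\|E\|_{L^r}+\|B\|_{L^s}\le A$ there. After a translation we may assume that $h_0=0$ on $D_4$.

Let $U=\{2<|x|<3\}$, and let $D'$ be a ball of measure one that is disjoint from $D_4$. The set $\mathcal G=\{g\in L^2(U):|g|\le1\}$ is closed and convex. For $g\in\mathcal G$ put
\[
f_g=g\chi_U+\frac{2|U|}{|D_1|}\chi_{D_1},\qquad h_g=h_0+\epsilon\Big(f_g-\chi_{D'}\int f_g\Big).
\]
The map $g\mapsto h_g$ is continuous into $\HH^p$. Fix $\epsilon>0$ so small that all $h_g$ lie in the above neighborhood. Let $(\nabla\phi_g,B_g)$ be the pair assigned to $h_g$, normalized by $\int_U\phi_g=0$. By Poincar\'e's inequality, $g\mapsto\phi_g$ is continuous and bounded into $W^{1,r}(U)$.

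For each $N\ge1$, the map $g\mapsto\cos(N\phi_g)$ sends $\mathcal G$ continuously into itself. Its image is precompact by Rellich's theorem. By Schauder's theorem it has a fixed point, whose potential we call $\phi_N$.

Apply \eqref{ChainRule} with $G(t)=N^{-1}\sin(Nt)$ and with $\zeta\in C_c^\infty(\{1<|x|<4\})$ equal to $1$ on $U$. We obtain
\begin{equation}\label{Small}
\epsilon\int_U\cos^2(N\phi_N)\le CA/N .
\end{equation}
Apply it again with $G(t)=t$ and with $\zeta\in C_c^\infty(D_3)$ such that $0\le\zeta\le1$ and $\zeta=1$ on $D_2$. We obtain
\begin{equation}\label{Large}
\epsilon|U|\le CA\|\phi_N\|_{L^r(U)} .
\end{equation}

Along a subsequence, $\phi_N\to\phi$ in $L^r(U)$. Then $\int_U\phi=0$, and $\phi\ne0$ by \eqref{Large}. Let $G_N(t)=\int_0^t\cos^2(Nu)\,du$. Since $G_N(t)=t/2+O(1/N)$, we have $G_N(\phi_N)\to\phi/2$ in $L^r(U)$. On the other hand, \eqref{Small} gives
\[
\|\nabla(G_N(\phi_N))\|_{L^1(U)}\le A\,\|\cos^2(N\phi_N)\|_{L^{r'}(U)}\longrightarrow0 .
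\]
As $U$ is connected, $\phi$ is constant, hence zero. This is a contradiction.
\end{proof}

\subsection{Functions that are not div-curl products}

\begin{proof}[Proof of Theorem \ref{NoDivCurl}]
Let
\[
h(x)=|x|^{-n/p}\big(\log(e/|x|)\big)^{-3}\chi_{D_1}(x)-c\,\chi_{D_2\setminus D_1}(x),
\]
with $c$ chosen so that $\int h=0$. Then $h\in L^p$, and $h\in L\log L$ when $p=1$. So $h\in\HH^p$. For every $\epsilon>0$,
\begin{equation}\label{Mass}
\int_{D_\rho}h\ge c_\epsilon\,\rho^{n-n/p+\epsilon},\qquad0<\rho\le\tfrac12 .
\end{equation}
Note that $n-n/p=n/s'-n/r$.

Suppose that $h=\nabla\phi\cdot B$ in $D_1$, where $\phi\in W^{1,r}(D_1)$, $B\in L^s(D_1)$ and $\dv B=0$. Constants may now depend on $\phi$ and $B$. Let $J\subset\R$ be an interval or the complement of one, and put $G_J(t)=\int_0^t\chi_J$. Since $h\ge0$ in $D_1$, \eqref{ChainRule} gives
\begin{equation}\label{Level}
\int_{D_\rho\cap\{\phi\in J\}}h\le\frac C\rho\int_{D_{2\rho}}|G_J(\phi)||B|,\qquad0<\rho\le\tfrac12 .
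\end{equation}

Assume first that $s<n/(n-1)$. Then $r\ge s'>n$. By Morrey's inequality, $\phi(D_\rho)$ lies in an interval $J$ of length at most $C\rho^{1-n/r}$. Using \eqref{Level} with radius $1/2$ and the bound $|G_J|\le|J|$, we get
\[
\int_{D_\rho}h\le\int_{D_{1/2}\cap\{\phi\in J\}}h\le C\rho^{1-n/r}.
\]
Since $n/s'<1$, this contradicts \eqref{Mass} for small $\epsilon$ and $\rho$.

Assume next that $r<n$. Then $\phi\in L^{r^*}(D_1)$, where $n/r^*=n/r-1$, and $r^*>s'$. Put $\lambda=\rho^{1-n/r+2\epsilon}$. By \eqref{Level} with $J=[-\lambda,\lambda]$ and H\"older's inequality,
\[
\int_{D_\rho\cap\{|\phi|\le\lambda\}}h\le C\lambda\rho^{n/s'-1}=C\rho^{n-n/p+2\epsilon}.
\]
By \eqref{Level} with radius $1/2$ and the complement of this interval,
\[
\int_{D_\rho\cap\{|\phi|>\lambda\}}h\le C\|(|\phi|-\lambda)_+\|_{L^{s'}(D_1)}\le C\lambda^{1-r^*/s'}=C\rho^{n-n/p+1-2\epsilon(r^*/s'-1)}.
\]
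For small $\epsilon$, the sum of these two bounds contradicts \eqref{Mass} as $\rho\to0$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{Model}}\label{SecApp}

Call a constant form $\lambda$ \emph{indivisible} if $\xi\wedge\lambda\ne0$ for every nonzero constant $1$-form $\xi$. This property is preserved by invertible linear maps. If $\lambda$ is indivisible of degree $n-k$, then by duality $\gamma\mapsto\lambda\wedge\gamma$ maps the constant $(k-1)$-forms onto the constant $(n-1)$-forms. The next lemma is the only place where the assumption $k_i\geq2$ is used.

\begin{lemma}\label{Algebra}
There are constant forms $\lambda_i$ of degree $k_i$, $1\le i\le m-1$, such that $\lambda=\lambda_1\wedge\cdots\wedge\lambda_{m-1}$ is indivisible.
\end{lemma}

\begin{proof}
Partition $\{1,\ldots,n\}$ into sets $I_1,\ldots,I_m$ with $|I_i|=k_i$. Let $J_i$ consist of the first $k_i$ elements of $I_m$, which is possible because $k_m$ is the largest degree. Put $\lambda_i=dx_{I_i}+dx_{J_i}$. Any two of the sets $J_i$ meet, so
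\[
\lambda=\sum_{i=0}^{m-1}\pm dx_{S_i},\qquad S_0=I_1\cup\cdots\cup I_{m-1},\quad S_i=(S_0\setminus I_i)\cup J_i .
\]
Since all $|I_i|\ge2$, the union of two different sets $S_i$ has at least $|S_0|+2$ elements. So the forms $\xi\wedge dx_{S_i}$ have no monomials in common. If $\xi\wedge\lambda=0$, they all vanish, and $\xi$ can involve only the $dx_a$ with $a\in\bigcap_iS_i$. This intersection is empty.
\end{proof}

\begin{lemma}\label{Cells}
Let $W$ be an open cube that is cut into convex cells by finitely many hyperplanes. Let $\sigma\in Z^\infty_{n-k}$ be constant and indivisible on each cell. Then for $1<q<\infty$ the map $\beta\mapsto\sigma\wedge\beta$ from $Z^q_k(W)$ to $L^q_0(W)$ has a bounded linear right inverse.
\end{lemma}

\begin{proof}
The map takes values in $L^q_0(W)$ by \eqref{Cancel}. Let $\Omega$ be a cell and $f\in L^q_0(\Omega)$. Bogovski\u{\i}'s operator gives an $(n-1)$-form $v\in W^{1,q}_0(\Omega)$ with $dv=f$. Applying a constant matrix to $v$, we get a $(k-1)$-form $\gamma\in W^{1,q}_0(\Omega)$ with $\sigma\wedge\gamma=v$. Then $\sigma\wedge d\gamma=(-1)^{n-k}f$. We thus have a bounded linear right inverse on $\bigoplus_\Omega L^q_0(\Omega)$. This is a closed subspace of finite codimension in $L^q_0(W)$, so it only remains to prove surjectivity.

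If surjectivity fails, there is a function $b$, constant on each cell but not on $W$, such that $\int b\,\sigma\wedge d\gamma=0$ for all test forms $\gamma$ in $W$. Then both $\sigma$ and $b\sigma$ are closed in $W$. Across a common facet of cells $\Omega,\Omega'$ with conormal $\xi$, this means
\[
\xi\wedge\sigma|_\Omega=\xi\wedge\sigma|_{\Omega'},\qquad b|_\Omega\,\xi\wedge\sigma|_\Omega=b|_{\Omega'}\,\xi\wedge\sigma|_{\Omega'} .
\]
Indivisibility gives $b|_\Omega=b|_{\Omega'}$. Any two cells are joined by a chain of cells with common facets, so $b$ is constant on $W$. This is a contradiction.
\end{proof}

We now pull $\lambda$ back by a Lipschitz map that vanishes on $\partial Q_0$ and has invertible differential almost everywhere. Folded maps of this kind are known, see for instance \cite{IVV}. We use an explicit one, based on the period doubling pattern of Kohn and M\"uller \cite{KM}.

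\begin{proof}[Proof of Lemma \ref{Model}]
For $u\in\R$ and $2^{l-1}\le t\le2^l$, $l\in\Z$, define
\[
\psi(u,t)=\dist\big(u,\ 2^l\Z\cup(t+2^l\Z)\big).
\]
The two definitions agree at $t=2^l$. The function $\psi$ is $1$-Lipschitz in each variable. It is piecewise affine on $\{t>0\}$, with differential $\pm du$ or $\pm(du-dt)$. Moreover,
\begin{equation}\label{Psi}
0\le\psi\le t,\qquad\psi(2u,2t)=2\psi(u,t),\qquad\psi(u+4,t)=\psi(u,t)\ \text{ for }t\le4 .
\end{equation}
Let $\delta(x)=\min_a\min(x_a,1-x_a)$. Define $\Phi=(\Phi_1,\ldots,\Phi_n)$ by
\[
\Phi_a(x)=\psi\big(x_a,\delta(x)/2\big)\ \text{ in }Q_0,\qquad\Phi=0\ \text{ outside }Q_0 .
\]
This map is Lipschitz on $\R^n$. With $\lambda_i$ as in Lemma \ref{Algebra}, the forms $\sigma_i=\Phi^*\lambda_i$ therefore belong to $Z^\infty_{k_i}(Q_0)$, and $\sigma=\Phi^*\lambda$.

A cube with closure in $Q_0$ is cut by finitely many hyperplanes into cells on which $\delta$ and $\Phi$ are affine. On such a cell, $d\delta=\pm dx_b$ for some $b$, and
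\[
d\Phi_a=\pm\big(dx_a-\tfrac12\epsilon_a\,d\delta\big),\qquad\epsilon_a\in\{0,1\}.
\]
Hence $|\det D\Phi|\ge1/2$. So $\sigma$ is constant and indivisible on each cell, and Lemma \ref{Cells} applies to every such cube.

Let $\mathcal W$ be the family of cubes $W=z+2^{-j}(-1,1)^n$ with $j\ge2$, $z\in2^{-j}\Z^n$ and $2^j\delta(z)\in\{2,3,4\}$. On $W$ we have $1<2^j\delta<5$, so these cubes have bounded overlap. The closed concentric cubes of half the size cover $Q_0$: given $x$, choose $j$ with $2\le2^j\delta(x)<4$, and take a nearest $z\in2^{-j}\Z^n$.

On $(-1,1)^n$, the function $y\mapsto2^j\delta(z+2^{-j}y)$ is a minimum of functions $c\pm y_a$ with $c\in\{2,\ldots,5\}$. It therefore belongs to a finite list that does not depend on $W$. By \eqref{Psi}, the map $y\mapsto2^j\Phi(z+2^{-j}y)$ is determined by this function and by $2^jz$ modulo $4$. So, up to translation and dilation, $\sigma|_W$ is one of finitely many forms. Lemma \ref{Cells} then provides right inverses $R^W:L^q_0(W)\to Z^q_k(W)$ whose norms are bounded uniformly in $W\in\mathcal W$.

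It remains to split $f\in L^q_0(Q_0)$ among these cubes, a step that is familiar from \cite{DRS}. Take a smooth partition of unity $(\eta_W)$ on $Q_0$ with $\eta_W\in C_c^\infty(W)$ and $|\nabla\eta_W|\lesssim1/\delta$. Let $v\in W^{1,q}_0(Q_0;\R^n)$ be Bogovski\u{\i}'s solution of $\dv v=f$, and put $f_W=\dv(\eta_Wv)$. Then $f_W\in L^q_0(W)$ and $\sum_Wf_W=f$. By Hardy's inequality,
\[
\sum_W\|f_W\|_{L^q}^q\lesssim\|\nabla v\|_{L^q}^q+\|v/\delta\|_{L^q(Q_0)}^q\lesssim\|f\|_{L^q}^q .
\]
By bounded overlap, $Rf=\sum_WR^Wf_W$ converges in $Z^q_k(Q_0)$. It defines a bounded linear map with $\sigma\wedge Rf=f$.
\end{proof}

\end{document}
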